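\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theor}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[subsubsection]{Definition}
\newtheorem{rem}[subsubsection]{Remark}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\trdeg}{tr.deg}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cO{\mathcal O}
\def\gC{\mathfrak C}\def\gY{\mathfrak Y}\def\gm{\mathfrak m}
\def\bP{\mathbf P}\def\eps{\varepsilon}\def\wt{\widetilde}\def\wh{\widehat}

\begin{document}

\title{Local uniformization below Albanese's bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Local uniformization, positive characteristic, valued function fields, forms of the disc.}

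\begin{abstract}
Albanese's bound on multiplicities keeps wild ramification out of the local uniformization problem in dimension $d$ only when the characteristic $p$ exceeds $d!$. We prove that all valuations on $d$-dimensional varieties over an algebraically closed field are log uniformizable as soon as $(p-1)(p-2)>(d-1)\,d!$. This includes all fourfolds in characteristic $p\ge 11$. The proof bounds the genus of a fibration by curves instead of a multiplicity, and uses that the reduction of a suitable form of the closed disc is either a line or a curve of large genus.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{History and motivation}

\subsubsection{Local uniformization}
Zariski \cite{Zar} resolved varieties of characteristic zero along valuations. We study the analogous problem in characteristic $p$, in the strong form proposed by Temkin \cite[\S2.1]{Tem23}. A valuation on an integral scheme $X$ is {\em log uniformizable} if for every closed $D\subsetneq X$ there is a cofinal family of blowings up $f\colon {\rm Bl}_V(X)\to X$ such that, at the center of the valuation, ${\rm Bl}_V(X)$ is regular and $f^{-1}(D\cup V)$ is an snc divisor. Temkin conjectures this for all quasi-excellent schemes and reduces the conjecture to valuations of height one. It is also one of the two hypotheses of his theorem on uniformization of adic points.

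In all characteristics the conjecture is known up to dimension three, by Cossart and Piltant \cite{CP}. In any dimension one can uniformize Abhyankar valuations \cite{KK05}, and all valuations after a finite extension of the function field \cite{KK09}, which can be taken purely inseparable \cite{Tem13}. The obstacle to avoiding the extension is the defect, see \cite{CM}.

\subsubsection{Large characteristic}
An extension of degree less than $p$ has no defect, so one can try to avoid the obstacle by bounding multiplicities. Albanese's method of projections \cite{Alb} leads to multiplicity at most $d!$ in dimension $d$, and this is the origin of the assumption $p>5$ in Abhyankar's theorem on threefolds \cite{Abh66}. Resolution in large characteristic is also the subject of the recent report \cite{PS}. We use nothing from that report, and we have not compared the numerical bounds.

When $p\le d!$, Albanese's bound no longer excludes wild ramification. The purpose of this paper is to prove local uniformization in this range, down to about $\sqrt{d\cdot d!}$.

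\subsection{Main results}

\subsubsection{Log uniformization}
Our main result is the following case of Temkin's conjecture.

\begin{theor}\label{mainth}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $d\ge1$ satisfy
\begin{equation}\label{bound}
(p-1)(p-2)>(d-1)\,d!.
\end{equation}
Then every valuation on an integral $k$-variety of dimension at most $d$ is log uniformizable.
\end{theor}

For $d=4,5,6$ the condition means $p\ge 11,\,29,\,67$, whereas $p>d!$ means $p\ge 29,\,127,\,727$. There is no restriction on the valuation, and the function field is not extended. Together with the main theorem of \cite[\S3.4]{Tem23} this gives the following.

\begin{cor}
Let $X$ be a smooth strictly analytic space of dimension $d$ over a field whose residue characteristic $p$ satisfies \eqref{bound}. If all points of $X$ are uniformizable, then so are all points of $X^{\rm ad}$.
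\end{cor}

\begin{rem}
We do not settle the conjecture. Fourfolds in characteristic $p\le 7$ are not covered, the ground field is assumed algebraically closed, and we prove nothing about global resolution.
\end{rem}

\subsubsection{Overview of the paper}
Section \ref{cutsec} introduces cuts, which allow an induction on dimension. Section \ref{discsec} proves the key theorem on forms of the disc. Section \ref{curvesec} constructs cuts from a fibration by curves with a small $\delta$-invariant. Section \ref{countsec} finds such a fibration and proves Theorem \ref{mainth}. The inequality \eqref{bound} is used only in Section \ref{countsec}.

\subsubsection{The method}
Suppose that a valuation is so close to a hypersurface that Newton's method retracts it onto the hypersurface. We call such a hypersurface a cut. Uniformizing it by induction and multiplying by a disc, we uniformize the valuation. This is a height one counterpart of the tubular neighborhoods in \cite[\S2.2]{Tem23}, and the estimate is the usual one from approximation theory \cite{Elk}.

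To find a cut we view the function field as a curve over a subfield $F$, as in \cite{KK09} and \cite{Tem13}. Over the algebraic closure of $F$ the valuation lies in a disc. We cannot extend $F$ algebraically, so we pass to its ultrapower instead. There the disc has a reduction, and if the latter is regular then we obtain a cut. Smoothness is not needed, because derivations of $F$ can be used in Newton's method. A computation in the spirit of Tate's genus change \cite{Tat52} shows that the reduction is a line unless a curve of genus at least $(p-1)(p-2)/2$ appears.

It remains to bound the genus. We degenerate a projective model $X\subset\bP^{N-1}$ so that the center of the valuation becomes a subvariety which spans $\bP^{N-1}$. A curve section can be passed through almost $N$ generic points of this subvariety, and by symmetry each of them absorbs the same amount of genus. The total genus is about $N(d-1)\,d!/2$, and this explains \eqref{bound}.

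\subsection{Conventions}
Throughout, $k$ is algebraically closed of characteristic $p>0$. All valuations on fields are real and written multiplicatively. We denote by $K^\circ$, $\wt K$, $\wh K$ and $K^h$ the valuation ring, residue field, completion and henselization of $K$. A {\em valued function field} is a finitely generated extension $K/k$ with a non-trivial valuation which is trivial on $k$. Its {\em dimension} is $\trdeg_kK$. It is {\em Abhyankar} if the dimension equals $\trdeg_k\wt K$ plus the rational rank of $|K^\times|$. An extension $K/F$ is {\em valuation-algebraic} if $\wt K/\wt F$ is algebraic and $|K^\times|/|F^\times|$ is torsion.

Given a regular local ring with a regular family of parameters, a {\em monomial} is a Laurent monomial in the parameters times a unit. If a normal local ring $R$ is dominated by $(K^h)^\circ$, then $R^h$ is a domain algebraic over $R$, so we view it as a subring of $(K^h)^\circ$.

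\section{Induction on dimension}\label{cutsec}

\subsection{Frames and cuts}

\subsubsection{Property (U)}
We say that a valued function field $K$ {\em satisfies} (U) if the following holds. For every finitely generated $k$-algebra $A\subset K^\circ$ with $\Frac(A)=K$ and every $0\ne b\in A$, there are $0\neq a_0\in bA$ and $a_1,\dots,a_r\in A$ with $|a_i|\le|a_0|$ such that the local ring of $A[a_1/a_0,\dots,a_r/a_0]$ at the center is regular and $a_0$ is a monomial in it.

\begin{lem}\label{abhlem}
Abhyankar function fields satisfy {\rm (U)}.
\end{lem}
\begin{proof}
By \cite[Theorem 3.4]{KK05} there is a transcendence basis $x_1,\dots,x_d$ such that $|x_1|,\dots,|x_\rho|$ is a basis of $|K^\times|$, the other $x_i$ are units with algebraically independent residues, and $K$ is unramified over $k(x)$. Thus $K^\circ$ is a localization of an \'etale $k(x)^\circ$-algebra. The ring $k(x)^\circ$ is a filtered union of local rings of smooth toric varieties with torus coordinates $x$. Hence $K^\circ$ is a filtered union of regular local rings $R_\sigma$, obtained from one another by adjoining Laurent monomials in $x$ and localizing. Any element of $K^\times$ is a Laurent monomial in $x$ times a unit of $K^\circ$, so it is a monomial in all large enough $R_\sigma$.

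Choose $R_\sigma\supset A$ and write it as a localization of an algebra $A[a_i/a_0]$. Write each $x_i$ as a fraction of elements of $A$. Any $R_{\sigma'}\supset R_\sigma$ in which $a_0$, $b$ and these numerators and denominators are monomials is as required.
\end{proof}

\subsubsection{Frames}\label{framesec}
Let $K$ be a valued function field of dimension $d$, and let $A\subset K$ be a finitely generated $k$-algebra with $\Frac(A)=K$. An {\em $A$-frame} is a tuple $u\in(K^\times)^n$ such that $k[u^{\pm1}]=A[1/g]$ for some $g\in A$. For a non-zero Laurent polynomial $f=\sum c_\alpha U^\alpha$ put
$$\|f\|=\max_\alpha|c_\alpha u^\alpha|,\qquad \nabla f=\Big(u_i\frac{\partial f}{\partial U_i}(u)\Big)_{1\le i\le n}.$$
Let $J(f_1,\dots,f_r)$ be the largest absolute value of an $r\times r$ minor of the matrix with rows $\nabla f_l$, divided by $\prod_l\|f_l\|$. Then $J\le1$. We call $f$ a {\em relation} if $f(u)=0$.

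\begin{defin}
Put $c=n-d$. A {\em cut} on $u$ consists of relations $f_1,\dots,f_c\in k[U^{\pm1}]$ and one more $f_0\in k[U^{\pm1}]$ such that
$$|f_0(u)|<J(f_0,\dots,f_c)^2\,\|f_0\|.$$
The field $K$ is {\em cuttable} if for every $A$ and every finite $S\subset K^\times$ some $A$-frame containing $S$ has a cut. It is {\em almost smooth} if for all $A$, $S$ and $\eps>0$ some $A$-frame containing $S$ has relations with $J(f_1,\dots,f_c)>1-\eps$.
\end{defin}

Appending a Laurent monomial in $u$ to the frame, together with its binomial relation, does not decrease $J$. So in both definitions it suffices that the elements of $S$ are Laurent monomials in $u$.

\subsubsection{Extension of constants}
Let $k'/k$ be a finitely generated field extension. The field $K'=\Frac(K\otimes_kk')$ has a valuation given by $|\sum a_i\otimes c_i|=\max|a_i|$ for $k$-linearly independent $c_i$. We view it as a valued function field over $k$.

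\begin{lem}\label{constlem}
If $K'$ is cuttable, then so is $K$.
\end{lem}
\begin{proof}
Write $k'=k(T)$, where $T$ is smooth and affine with invertible \'etale coordinates $w_1,\dots,w_r$. Given $A$ and $S$, choose a cut $f_0,\dots,f_c$ on an $(A\otimes\cO(T))$-frame $u$ containing $S$ and $w$. Dividing by monomials, we assume that $\|f_l\|=1$.

The $K$-linear derivations $\partial_a=w_a\partial/\partial w_a$ of $K'$ have norm at most $1$. The product of $\nabla f_l$ with the column $(\partial_au_i/u_i)_i$ is $\partial_a(f_l(u))$. It vanishes for $l>0$ and has absolute value at most $|f_0(u)|<J(f_0,\dots,f_c)$ for $l=0$. So the $w$-columns of the matrix $(\nabla f_l)$ are $K'^\circ$-linear combinations of the other columns, up to errors smaller than $J$. Consequently, $J$ is attained on a minor which avoids the $w$-columns.

Specialization at a general point $\tau\in T(k)$ preserves the absolute values of any finitely many elements of $K'$. Thus $u(\tau)$ is an $A$-frame containing $S$, and $f_0,\dots,f_c$ together with the relations $W_a-w_a(\tau)$ form a cut on it.
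\end{proof}

\subsection{The induction step}

\begin{lem}\label{cutlem}
Let $K$ be a cuttable valued function field of dimension $d$. If all valued function fields of dimension $d-1$ satisfy {\rm (U)}, then so does $K$.
\end{lem}
\begin{proof}
Let $A$ and $b$ be given. We can assume that $A[1/b]$ is regular. Choose a cut on an $A$-frame $u$ which contains $b$, generators of $A$, and an element of absolute value less than $1$. Normalize it so that $\|f_l\|=1$. Let $M$ be a square submatrix of $(\nabla f_l)$, say on the first $c+1$ columns, whose determinant $\Delta$ satisfies $|\Delta|=J$. Then $T=f_0(u)/\Delta^2$ satisfies $|T|<1$. Let $Q$ consist of the exponents occurring in the $f_l$ and the exponents of those $u_i^{\pm1}$ that lie in $K^\circ$. Let $(A_1,\gm)$ be the local ring at the center of the normalization of $k[u^Q,T]$. It contains $A$.

Step 1. {\it Retraction onto the cut.} Write $f=(f_0,\dots,f_c)$ and $e_0=(1,0,\dots,0)$. Put $u'_i=u_i(1+\Delta Y_i)$ for $i\le c+1$ and $u'_i=u_i$ for the other $i$. Taylor's formula gives
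$$f(u')=\Delta^2Te_0+\Delta MY+\Delta^2G(Y),$$
where $G$ has entries in $k[u^Q][Y_i,(1+\Delta Y_i)^{-1}]$ and order at least two in $Y$. By Hensel's lemma the system $Y+{\rm adj}(M)(Te_0+G(Y))=0$ has a solution in the maximal ideal of $A_1^h$. For this solution $f(u')=0$. The minor $\Delta'$ computed at $u'$ is $\Delta$ times a unit of $A_1^h$. In particular, it is non-zero, so $K_0=k(u')\subset K^h$ has dimension at most $d-1$. Put $A'=k[u'^Q]$ and $T'=f_0(u)/\Delta'^2$. Then $\Frac(A')=K_0$ and $A'[T']\subset A_1^h$.

Conversely, $u_i=u'_i(1+\Delta'Y'_i)$ with $|Y'_i|<1$. Expanding the equation $f(u)=\Delta'^2T'e_0$ at $u'$ we get
\begin{equation}\label{reverse}
Y'+{\rm adj}(M')(G'(Y')-T'e_0)=0.
\end{equation}
This system is \'etale over $A'[T']$ at the center. So $K$ is algebraic over $K_0(T')$, the dimension of $K_0$ is $d-1$, and $T'$ is transcendental over $K_0$.

Step 2. {\it A regular henselian ring.} Apply (U) to $A'$ and the element $\Delta'\prod_{\alpha\in Q}u'^\alpha$. We obtain a regular local ring $P\subset K_0^\circ$ with parameters $z_1,\dots,z_m$. Let $P_0$ be the localization of $P[T']$ at $(z,T')$. By uniqueness in Hensel's lemma for \eqref{reverse}, $Y'$ lies in the maximal ideal of $P_0^h$. Hence $u_i/u'_i$ and $\Delta/\Delta'$ are units of $P_0^h$. It follows that $P_0^h$ dominates $A_1^h$, and that $u_i$ and $\Delta$ are monomials in $P_0^h$.

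The vector $(-\log|z_i|,-\log|T'|)$ lies in the interior of the positive orthant. Choose a regular subdivision of the orthant in which the smallest cone containing this vector has all its rays in the interior. Let $P_1$ be the local ring at the center of the corresponding toric modification of $P_0$, and let $R=P_1^h$. This ring is regular and has an snc toric boundary, all of whose components lie over the closed point of $P_0$. From now on, monomials in $R$ are taken with respect to this boundary. By (U) and the construction, $P_1$ is a localization of $A'[T'][g_1/g_0,\dots,g_r/g_0]$, where $g_i\in A'[T']$ and $g_0$ is a monomial. By our choice of the cone, $\gm^N\subset g_0R$ for some $N$.

Step 3. {\it Descent to $K$.} The ideal $I=(g_0,\dots,g_r)+\gm^NA_1^h$ is open in $A_1^h$, so it is generated by $I_1=I\cap A_1$. Let $\gamma\in I_1$ have maximal absolute value, and let $R_1$ be the local ring at the center of the normalization of $A_1[I_1/\gamma]$. Since $IR=g_0R=\gamma R$, we have $R_1^h\subset R$. On the other hand, $IR_1^h=\gamma R_1^h=g_0R_1^h$, so $R_1^h$ contains $P_1$. Thus $R_1^h=R$, and $R_1$ is regular.

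Write $k[u^{\pm1},1/\Delta]=A[1/g]$ with $g\in bA$. Then $g$ is invertible off the boundary of $R$, so it is a monomial. The normalization of $k[u^Q,T]$ lies in $A[1/g]$, hence we can take $\gamma=a/g^l$ with $a\in A$, and $a$ is a monomial too. Therefore $R_1$ is a localization of an algebra $A[a_i/a_0]$, where $a_0$ is a power of $ga$.

It remains to see that $a_0$ is a monomial already in $R_1$. The boundary components of $R$ define distinct discrete valuations of $\Frac(A_1^h)\supset K_0(T')$, all centered at the closed point. They remain distinct on $K$, because $A_1$ is $\gm$-adically dense in $A_1^h$. So each prime factor of $a_0$ in $R_1$ vanishes on only one of them, and it vanishes to order one since $R=R_1^h$.
\end{proof}

\section{Forms of the closed disc}\label{discsec}
In this section $\Phi$ is a spherically complete field of characteristic $p$ with $[\Phi:\Phi^p]<\infty$ and $|\Phi^\times|=\mathbb R_{>0}$. Its residue field is denoted $\kappa$. Finite extensions of $\Phi$ have the same properties.

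\subsection{Virtual discs}

\subsubsection{Normal models}
The field $\Phi$ is stable and its value group is divisible. So by the finiteness theorem of \cite[\S6.4.1]{BGR}, a finite homomorphism $\cA\to\cA'$ of reduced affinoid algebras induces a finite homomorphism $\cA^\circ\to\cA'^\circ$. In particular, $\cA^\circ$ is an admissible $\Phi^\circ$-algebra with reduced special fiber $\wt\cA$. Thus an admissible formal scheme with reduced generic fiber has a finite normalization in its generic fiber, and the special fiber of the latter is reduced. We call such models {\em normal}. Conversely, a model with reduced special fiber is normal. So a normal model stays normal under ground field extensions wherever its special fiber is geometrically reduced. The same facts hold over complete algebraically closed fields.

\subsubsection{The reduction of a virtual disc}
A {\em virtual disc} is a connected affinoid space $D=\mathcal M(\cA)$ which becomes a disjoint union of closed discs over the completed algebraic closure of $\Phi$. These discs are conjugate, so the reduction of each of them maps onto $\Spec\wt\cA$ by an integral morphism. Hence $\Spec\wt\cA$ is an integral curve with a single place at infinity, and the units of $\wt\cA$ are algebraic over $\kappa$. Let $Z(D)$ be the projective curve obtained by adding one regular point $\infty$, and put $h(D)=\dim_\kappa H^1(Z(D),\cO)$. We say that $D$ {\em reduces to a line} if $\wt\cA=\kappa'[T]$ for a field $\kappa'$. The extension $\kappa'/\kappa$ may be inseparable.

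The first lemma is MacLane's argument with key polynomials \cite{Mac}. The second uses a trace as in \cite[\S3.2]{Tat67}.

\begin{lem}\label{maclem}
If $\Phi[t]$ is dense in $\cA$ for some $t$, then $D$ reduces to a line.
\end{lem}
\begin{proof}
Let $\phi\in\Phi[t]$ be a non-zero polynomial of minimal degree with a zero on $D$, scaled so that $|\phi|=1$. Then $\wt\phi$ is not a unit, so it is transcendental over the algebraic closure $\kappa'$ of $\kappa$ in $\wt\cA$. Non-zero polynomials of smaller degree are units of $\cA$, so those of norm one reduce to elements of $\kappa'$. Therefore $|\sum a_i\phi^i|=\max|a_i|$ whenever $\deg a_i<\deg\phi$, and $\wt\cA=\kappa'[\wt\phi]$.
\end{proof}

\begin{lem}\label{tracelem}
If $\Omega_D$ is trivial, then $D\otimes\Phi^{1/q}$ reduces to a line for some power $q$ of $p$.
\end{lem}
\begin{proof}
Replacing $\Phi$ by its algebraic closure in $\cA$, which is separable over it, we assume that $D$ is geometrically connected. Replacing $\Phi$ by some $\Phi^{1/q}$, we assume that $\cA\otimes\Phi'=\Phi'\{t_0\}$ for a finite Galois extension $\Phi'/\Phi$. We can rescale a generator $\omega$ of $\Omega_D$ and the coordinate $t_0$ so that $dt_0/\omega$ reduces to $1$. For $\sigma\in{\rm Gal}(\Phi'/\Phi)$ the reduction of the coordinate $\sigma t_0$ is linear in $\wt t_0$ with derivative $1$. So $|\sigma t_0-t_0-b_\sigma|\le\theta$ for some $b_\sigma\in\Phi'$ and $\theta<1$.

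Choose $\lambda\in\Phi'$ of trace one and $q$ such that $|\lambda|^{1/q}\theta<1$. The element $t=\sum_\sigma\sigma(\lambda^{1/q}t_0)$ of $\cA\otimes\Phi^{1/q}$ differs from $t_0$ by a constant and a function of norm less than one. So the polynomials in $t$ are dense, and Lemma \ref{maclem} applies.
\end{proof}

\subsection{The key theorem}

\subsubsection{One Frobenius step}

\begin{lem}\label{steplem}
Assume that $\Omega_D$ is trivial, that $D\otimes\Phi^{1/p}$ reduces to a line, and that $2h(D)<(p-1)(p-2)$. Then $D$ reduces to a line.
\end{lem}
\begin{proof}
Frobenius identifies $\cA\otimes\Phi^{1/p}$ with $\cA_1=\Phi\cA^p\subset\cA$, so $\wt\cA_1=\kappa'[T]$. The algebra $\cA$ is locally free of rank $p$ over $\cA_1$, and $\wt\cA$ is finite and free over $\kappa'[T]$. By Nakayama's lemma, lifts of a basis of $\wt\cA$ form a basis $b_0,\dots,b_{p-1}$ of $\cA^\circ$ over $\cA_1^\circ$. Thus $\pi\colon Z=Z(D)\to\bP^1_{\kappa'}$ is purely inseparable of degree $p$.

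Let $\partial$ be a nowhere vanishing vector field on $D$, scaled so that $\max|\partial b_j|=1$. It is $\cA_1$-linear and reduces to a non-zero derivation $\wt\partial$ of $\wt\cA$ over $\kappa'[T]$. Note that the Wronskian of $1,z,\dots,z^{p-1}$ with respect to $a\cdot d/dz$ is a non-zero constant times $a^{p(p-1)/2}$. Applying this to local coordinates on $D$, we see that $W=\det(\partial^ib_j)_{0\le i,j<p}$ is a unit of $\cA$. Its reduction is the Wronskian of the $\wt b_j$, which is non-zero since they are linearly independent over the constants of $\wt\partial$. The spectral norm of $\cA$ is multiplicative, so $\wt W$ is a unit of $\wt\cA$, and $\ord_\infty\wt W=0$.

Let $e\in\{1,p\}$ be the ramification index of $\pi$ at $\infty$. The ring $\cO_{Z,\infty}$ has a basis $1,\theta,\dots,\theta^{p-1}$ over $\cO_{\bP^1,\infty}$. Put $\mu=\ord_\infty(\wt\partial\theta)$. The degree of $\pi_*\cO_Z$ is the order at $\infty\in\bP^1$ of the determinant which expresses the $\wt b_j$ through the $\theta^i$. Comparing the two Wronskians gives $e\deg\pi_*\cO_Z+\mu p(p-1)/2=0$. So, with dimensions taken over $\kappa'$,
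$$h^0(\cO_Z)-h^1(\cO_Z)=p-\frac{\mu\,p(p-1)}{2e}.$$
We claim that $h^1=0$ and that $\infty$ is rational over the field $H^0(\cO_Z)$. This implies that $Z$ is a projective line over that field and proves the lemma.

Assume that $e=1$. Since $h^0\le p$, we have $\mu\ge0$. If $\mu\ge1$, then $h^1\ge1-p+p(p-1)/2=(p-1)(p-2)/2$, contrary to the assumption. So $\mu=0$, $h^0=p$ and $h^1=0$, as claimed.

Assume that $e=p$. Then $\infty$ is $\kappa'$-rational, $h^0=1$ and $h^1=(\mu-2)(p-1)/2$. If $\kappa'/\kappa$ is inseparable, then $h(D)\ge ph^1$, and the assumption forces $\mu=2$. If $\kappa'/\kappa$ is separable, then $Z$ is smooth over $\kappa$ at $\infty$, hence geometrically reduced. In this case the reduction of $D$ commutes with ground field extensions, so $Z$ is geometrically a disjoint union of projective lines. In both cases $h^1=0$.
\end{proof}

\subsubsection{A genus inequality}
Let $\gC$ be a normal formal model of a smooth projective geometrically connected curve over $\Phi$, and let $\zeta\in\gC_s$ be a closed point. We say that a virtual disc $D$ {\em lies over} $\zeta$ if it specializes to $\zeta$ and is a connected component of $\{|\eta|\le1\}$, for a function $\eta$ on the generic fiber of an affine neighborhood of $\zeta$. Let $\delta_\zeta$ be the $\kappa$-codimension of $\cO_{\gC_s,\zeta}$ in its normalization. The next lemma is a local form of the classical genus inequalities for valued function fields, cf.\ \cite{GMP}.

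\begin{lem}\label{genuslem}
If $D$ lies over $\zeta$, then $h(D)\le\delta_\zeta$.
\end{lem}
\begin{proof}
Choose $\varpi\in\Phi$ with $0<|\varpi|<1$ such that $\varpi\eta$ is regular near $\zeta$, and functions $b_i$ which cut out $\zeta$ on $\gC_s$. Replacing the $b_i$ by their powers we achieve that $|b_i|\le|\varpi|$ on $D$. Let $\gC'$ be the normalized blowing up of $(\varpi,\varpi\eta,b_i)$. It is isomorphic to $\gC$ away from $\zeta$, and $\Spf\cA^\circ$ is a connected component of its $\varpi$-chart.

Write $\gC'_s=C_1\cup C_2$, where $C_2$ is the union of the components contracted to $\zeta$ and $C_1$ is the union of the others. Since $C_1$ is a partial normalization of $\gC_s$ at $\zeta$, we have $\chi(\cO_{C_1})\le\chi(\cO_{\gC_s})+\delta_\zeta$. By flatness,
$$\chi(\cO_{\gC_s})=\chi(\cO_{\gC'_s})=\chi(\cO_{C_1})+\chi(\cO_{C_2})-h^0(\cO_{C_1\cap C_2}).$$
Every connected component of the reduced curve $C_2$ meets $C_1$, so $h^0(\cO_{C_2})\le h^0(\cO_{C_1\cap C_2})$. Hence $h^1(\cO_{C_2})\le\delta_\zeta$. Finally, $Z(D)$ is a partial normalization of a component of $C_2$, so $h(D)\le h^1(\cO_{C_2})$.
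\end{proof}

\begin{theor}\label{keyth}
Assume that $\gC_s$ is geometrically reduced at $\zeta$ and that its $\delta$-invariant at a geometric point over $\zeta$ satisfies $2\delta<(p-1)(p-2)$. Then every virtual disc $D$ which lies over $\zeta$ and has trivial $\Omega_D$ has a regular reduction.
\end{theor}
\begin{proof}
Reduction commutes with finite unramified extensions of $\Phi$. After such an extension, and after passing to a connected component of $D$, we can assume that there is only one geometric point over $\zeta$. Then $\delta_\zeta\le\delta$. The same holds over every $\Phi^{1/q}$, since the model stays normal near $\zeta$. By Lemma \ref{genuslem}, $h(D\otimes\Phi^{1/q})\le\delta$ for all $q$. Starting from Lemma \ref{tracelem} and descending by Lemma \ref{steplem}, we find that $D$ reduces to a line.
\end{proof}

\begin{rem}
The constant in Lemma \ref{steplem} is sharp for odd $p$. Take $a\in\Phi^\circ$ with $\wt a\notin\kappa^p$. The domain $|z|\le1$ in the curve $y^p=z+az^p$ is a virtual disc with trivial $\Omega$, and it becomes a disc over $\Phi^{1/p}$. Its reduction is one of Russell's forms of the line \cite{Rus} and has genus $(p-1)(p-2)/2$.
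\end{rem}

\section{From curves to cuts}\label{curvesec}
In this section $F\subset K$ are valued function fields, and $B$ is a smooth $F$-domain of dimension $m\le1$ with $\Frac(B)=K$.

\subsection{Relative frames}

\subsubsection{Two conditions}
A {\em relative frame} is a tuple $u\in(K^\times)^n$ such that $F[u^{\pm1}]=B[1/g]$ for some $g$. We use the notation of \S\ref{framesec} for Laurent polynomials over $F$. Let $\partial=(\partial_1,\dots,\partial_s)$ be derivations of $\wh F$, where $s\le\trdeg_kF$. They act on polynomials through the coefficients. We define $J_\partial$ in the same way as $J$, using the longer rows $(\nabla f,(\partial_1f)(u),\dots,(\partial_sf)(u))$. Consider the following conditions on a finite set $S\subset B\setminus\{0\}$.
\begin{itemize}
\item[(R)] For every $\eps>0$ there are a relative frame $u$, derivations $\partial_j$ of norm at most $1+\eps$, and relations $f_1,\dots,f_{n-m}$ with $J_\partial(f_1,\dots,f_{n-m})>1-\eps$, such that each element of $S$ is an $F$-multiple of a Laurent monomial in $u$.
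\item[(C)] There is $\theta<1$ such that for every $\eps>0$ there are data as in (R) and a polynomial $f_0$ with $J_\partial(f_0,\dots,f_{n-m})>1-\eps$ and $|f_0(u)|\le\theta\|f_0\|$.
\end{itemize}

\begin{lem}\label{towerlem}
Let $F$ be almost smooth. If {\rm (R)} holds for all $S$, then $K$ is almost smooth. If {\rm (C)} holds for all $S$, then $K$ is cuttable.
\end{lem}
\begin{proof}
Let $A\subset K$ and a finite $S_0\subset K^\times$ be given. Choose a finitely generated $A_F$ with $\Frac(A_F)=F$. Localizing $A$, we assume that it contains $A_F$ and generators of $B$. Let $S$ contain numerators and denominators of the elements of $S_0$ and of generators of $A$, and choose data as in (R) or (C). Then $F[u^{\pm1}]=F\cdot A[1/g]$ for some $g\in A$, so $A_F[1/g_1][u^{\pm1}]=A[1/gg_1]$ for some $g_1\in A_F$.

Choose an $A_F[1/g_1]$-frame $a$ of $F$ which contains the non-zero coefficients of the $f_l$ and the scalars needed to express $S$, and which has a full set of relations $h_i$ with $J(h)>1-\eps$. Then $(a,u)$ is an $A$-frame, and the elements of $S_0$ are Laurent monomials in it. Replacing each coefficient by the corresponding variable, we view $f_l$ as a polynomial over $k$. This does not change $\|f_l\|$.

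Normalize all polynomials to have norm one. The vectors $(\partial_ja_i/a_i)_i$ have norm at most $1+\eps$, are killed by the rows $\nabla h_i$, and pair with $\nabla f_l$ to $(\partial_jf_l)(u)$. Multiply the matrix of $(h,f)$ on the right by the coordinate vectors of a minor realizing $J(h)$, followed by the vectors corresponding to the columns of a minor realizing $J_\partial(f)$. The product is block triangular. By the Cauchy--Binet formula, $J(h,f)\ge(1-\eps)^2(1+\eps)^{-s}$. Both claims follow by taking $\eps$ small.
\end{proof}

\subsubsection{Discretely valued base}

\begin{lem}\label{discretelem}
If $|F^\times|$ is discrete, then {\rm (R)} holds for all $S$. If, moreover, $m=1$ and $K/F$ is valuation-algebraic, then {\rm (C)} holds for all $S$.
\end{lem}
\begin{proof}
Let $\pi$ be a uniformizer of $F$. Take an affine $F^\circ$-model of $B$ on which the valuation is centered. Since $B$ is smooth, the model can be resolved by blowings up in the special fiber, see \cite{Lip} and \cite[\S8.3.4]{Liu}. Further quadratic transforms along the valuation exhaust $K^\circ$ by \cite{Abh56}. So we can assume that the branches of the special fiber at the center are given by regular parameters $a_1,\dots,a_r$, and that $\pi$ and the elements of $S$ are monomials in them. Under the additional assumptions the center is a closed point, and we can achieve that $r=1$ because $|K^\times|$ has rational rank one.

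Choose a small affine neighborhood $\Spec\cB$ of the center with $\cB[1/\pi]=B[1/g]$. Choose generators $w_i$ of $\cB$ which are units at the center and include the unit parts of $\pi$ and of the elements of $S$, say $\pi=a^\nu w_1$. We take the relative frame $(a,w)$ and the relation $f_1=\pi-A^\nu W_1$. The variety $\Spec\cB/(a)\subset\Spec\wt F[W]$ has dimension $m+1-r$ and is regular at the center $\xi$. So there are relations $f_2,\dots,f_{n-m}\in F^\circ[A,W]$ whose images modulo $(\pi,A)$ are part of a regular family of parameters of $\wt F[W]_\xi$. Under the additional assumptions, let $f_0$ lift one more parameter.

Regular parameters have independent absolute differentials at $\xi$. Write $\wh F=\wt F((\pi))$, and let $\partial$ consist of $\pi\,\partial/\partial\pi$ and a basis of the derivations of $\wt F$. The column of $\pi\,\partial/\partial\pi$ has an entry of absolute value $\|f_1\|$ in the row of $f_1$, and entries of absolute value less than one in the other rows. Hence $J_\partial=1$.
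\end{proof}

\subsection{Densely valued base}
In this subsection $|F^\times|$ is dense.

\subsubsection{The ultrapower}
Fix a non-principal ultrafilter on $\mathbb N$. For a valued field $L$, let $L^\natural$ be the field of bounded sequences in $L$ modulo those which tend to zero along the ultrafilter. Put $\Phi=F^\natural=(\wh F)^\natural$ and $\kappa=\wt\Phi$. Then $|\Phi^\times|=\mathbb R_{>0}$, and $\Phi$ is spherically complete by the usual diagonal argument. The homomorphism $B_\Phi=B\otimes_F\Phi\to K^\natural$ defines a point $x^\natural$ of $(\Spec B_\Phi)^{\rm an}$.

\begin{lem}\label{pbasislem}
The field $\Phi$ has a finite $p$-basis $t_1,\dots,t_s$ of units which reduces to a $p$-basis of $\kappa$. Moreover, $s\le\trdeg_kF$, and each $t_j\partial/\partial t_j$ is represented by a sequence of derivations of $\wh F$ whose norms tend to $1$.
\end{lem}
\begin{proof}
We have $[\wh F:\wh F^p]=p^s\le[F:F^p]$. Fix $\eps>0$. Choose a $p$-basis of $\wh F$ inductively, so that the distance from $t_j$ to the complete field $L=\wh F^p(t_1,\dots,t_{j-1})$ is at least $(1-\eps)|t_j|$. Multiplying by a $p$-th power, we also achieve that $1-\eps\le|t_j|\le1$.

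Let $\alpha$ have degree less than $p$ over $L$. All its conjugates are at the same distance from $t_j$, and their average lies in $L$. Therefore $|t_j-\alpha|\ge(1-\eps)\max(|t_j|,|\alpha|)$. Factoring polynomials of degree less than $p$, we deduce that
$$\Big|\sum_{0\le\beta_j<p}a_\beta^pt^\beta\Big|\ge(1-\eps)^{s(p-1)}\max_\beta|a_\beta^pt^\beta|\qquad(a_\beta\in\wh F).$$
So $t_j\partial/\partial t_j$ has norm at most $(1-\eps)^{-s(p-1)}$. Letting $\eps$ tend to zero, we get units $t_j\in\Phi^\circ$ such that the monomials $t^\beta$ form an orthonormal basis of $\Phi$ over $\Phi^p$. The lemma follows.
\end{proof}

In particular, Section \ref{discsec} applies to $\Phi$.

\subsubsection{Regular special fibers}

\begin{lem}\label{modellem}
Let $\cB$ be a finitely generated $\Phi^\circ$-subalgebra of $B_\Phi$ with generic fiber $B_\Phi$, on which $x^\natural$ has a center $\xi$. Assume that $\cB\otimes\kappa$ is regular at $\xi$ and $S\subset\Phi^\times\cB_\xi^\times$. Then {\rm (R)} holds. If $\xi$ is not a generic point of the special fiber, then {\rm (C)} holds.
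\end{lem}
\begin{proof}
We adjoin to $\cB$ multiples of the elements of $S$ which are units at $\xi$. This does not change $\cB_\xi$. Choose a finite-dimensional $F$-subspace $V\subset B$ containing $1$ and $S$ such that $V_\Phi$ contains generators of $\cB$. Then choose generators $u_1,\dots,u_n\in V_\Phi$ of $\cB$ which span $V_\Phi$, include the above multiples, and are units at $\xi$. The last condition is achieved by adding $1$ where necessary.

By flatness the special fiber has pure dimension $m$. So the kernel of $\Phi^\circ[U]\to\cB$ contains $f_1,\dots,f_{n-m}$ whose reductions are part of a regular family of parameters of $\kappa[U]_\xi$. If $\xi$ is not generic, let $f_0\in\Phi^\circ[U]$ lift one more parameter. Then $|f_0(u)|<1$ at $x^\natural$. The absolute differentials of the reductions are independent at $\xi$, and $\Omega_{\kappa[U]/\mathbb F_p}$ has the basis $d\log U_i$, $d\log\wt t_j$ there. Hence $J_\partial=1$ at $x^\natural$ for $\partial_j=t_j\partial/\partial t_j$.

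We now represent these data by sequences. Choose tuples $u^{(\nu)}\in V^n$ representing $u$, in which the multiples of elements of $S$ remain such multiples. For almost all $\nu$ they span $V$, and so are relative frames. Let $r$ bound the degrees of the $f_l$. Evaluation at a tuple spanning $V$ maps the polynomials of degree at most $r$ onto the fixed space $V^r$. By Cramer's rule, applied to a minor which is non-zero at $u$, each $f_l$ with $l>0$ is represented by exact relations $f_l^{(\nu)}\in F[U]$ of $u^{(\nu)}$. Represent $f_0$ arbitrarily in the same degree, and $\partial$ as in Lemma \ref{pbasislem}. All the absolute values involved converge along the ultrafilter, so the data with a suitable index $\nu$ satisfy (R) or (C).
\end{proof}

\begin{lem}\label{disclem}
Assume that $B$ is finite over a polynomial ring $F[z]$, and let $\eta\in\Phi[z]$ be non-constant. Let $D$ be a connected component of $\{|\eta|\le1\}\subset(\Spec B_\Phi)^{\rm an}$ which contains $x^\natural$ and has a regular reduction. Assume that $|s(x^\natural)|=\sup_D|s|$ for all $s\in S$. Then {\rm (R)} holds. If $|\eta(x^\natural)|<1$, then {\rm (C)} holds.
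\end{lem}
\begin{proof}
Let $\cA=B_\Phi\otimes_{\Phi[\eta]}\Phi\{\eta\}$. The module $\wt\cA$ is finite and free over $\kappa[\wt\eta]$. Lift its basis to elements $b_i\in B_\Phi$. They form a basis of $\cA^\circ$ over $\Phi^\circ\{\eta\}$. Their determinant $\Delta\in\Phi[\eta]$ with respect to a $\Phi[\eta]$-basis of $B_\Phi$ is a unit of $\Phi\{\eta\}$, so we can scale it to have reduction $1$. Then
$$B_\Phi\cap\cA^\circ\subset\bigoplus_i\Phi^\circ[\eta,1/\Delta]\,b_i.$$
Let $\cB$ be generated by $\eta$, the $b_i$ and small multiples of generators of $B$. The right hand side equals $\cB[1/\Delta]$, so $\cB\otimes\kappa=\wt\cA$.

Let $e\in\cB$ reduce to the idempotent of $D$. For $s\in S$ choose $c\in\Phi$ with $|c|=\sup_D|s|$. For large $N$ the element $e^Ns/c$ lies in $B_\Phi\cap\cA^\circ$ and has absolute value one at $x^\natural$. So $s/c$ is a unit at the center, and Lemma \ref{modellem} applies. If $|\eta(x^\natural)|<1$, then the center is a closed point.
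\end{proof}

\subsection{A criterion for cuttability}

\subsubsection{Almost smoothness}
The following result is a quantitative relative of the theorem of Gabber and Ramero on the cotangent complex of a valuation ring \cite[\S6.5]{GR}.

\begin{theor}\label{almostth}
Every valued function field is almost smooth.
\end{theor}
\begin{proof}
Choose a separating transcendence basis $x_1,\dots,x_d$ with $|x_1|<1$. The field $k(x_1)$ is almost smooth, as one sees from the frames $(x_1,x_1-c_1,\dots,x_1-c_r)$. By Lemmas \ref{towerlem} and \ref{discretelem} it remains to check (R) for a densely valued $F$ in two cases.

If $B=K$ is finite separable over $F$, apply Lemma \ref{modellem} to $\cB=(B_\Phi)^\circ$, whose special fiber is a product of fields. If $B=F[z]$, there is a virtual disc $D=\{|\eta|\le1\}$ containing $x^\natural$ such that $|s(x^\natural)|=\sup_D|s|$ for $s\in S$. Indeed, if $x^\natural$ has type 2, take the disc with Shilov point $x^\natural$. Otherwise it has type 1 or 4, and we take a disc on which $S$ has no zeros. Now apply Lemmas \ref{maclem} and \ref{disclem}.
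\end{proof}

\subsubsection{The criterion}

\begin{theor}\label{curveth}
Let $K$ be the function field of a smooth projective geometrically connected curve $C\subset\bP^{N-1}_F$, and assume that $K/F$ is valuation-algebraic. If $|F^\times|$ is dense, let $\gC$ be the normalization of the formal closure of $C_\Phi$ in $\bP^{N-1}_{\Phi^\circ}$, and assume that the specialization $\zeta\in\gC_s$ of $x^\natural$ satisfies the assumptions of Theorem \ref{keyth}. Then $K$ is cuttable.
\end{theor}
\begin{proof}
The valuation defines a point $x$ of the analytic curve $C_{\wh F}$, and $x$ specializes to a closed point of $\bP^{N-1}_{\wt F}$. Let $z$ be a non-constant coordinate on a standard chart containing this point, and let $B$ be the integral closure of $F[z]$ in $K$. By Theorem \ref{almostth} and Lemmas \ref{towerlem} and \ref{discretelem}, it suffices to check (C) for a given $S$ when $|F^\times|$ is dense.

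The points with the same specialization in $\bP^{N-1}_{\wt F}$ as $x$ form an open set. Let $\mathcal U$ be obtained from it by removing the zeros of $S$ and the zeros and poles of a non-zero differential of $K/F$. Let $x'$ be a point over $x$ after extension of scalars to the completed algebraic closure. It has type 1 or 4, so the preimage of $\mathcal U$ contains an open disc around $x'$, see \cite[\S3.6]{Ber}. The point $z(x')$ has a basis of neighborhoods $\{|z-a|\le r\}$, where $a$ is algebraic over $F$ and $|z-a|<r$ at $x'$. For a small one, the connected component of $x'$ in its preimage lies in that open disc, and hence is a closed disc.

Let $\eta\in F[z]$ be the multiple of the minimal polynomial of $a$ for which $\{|z-a|\le r\}$ is a component of $\{|\eta|\le1\}$. It exists after a slight decrease of $r$, since $|F^\times|$ is dense. Then $|\eta(x)|<1$, and the component of $x$ in $\{|\eta|\le1\}$ lies in $\mathcal U$ and is geometrically a union of conjugate closed discs. Let $D$ be the component of its base change to $\Phi$ which contains $x^\natural$. It specializes to finitely many closed points of $\gC_s$, hence by connectedness to $\zeta$ only. Also, $\Omega_D$ is trivial and the elements of $S$ have constant absolute value on $D$. By Theorem \ref{keyth} the reduction of $D$ is regular, and Lemma \ref{disclem} gives (C).
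\end{proof}

\section{The choice of a fibration}\label{countsec}
Let $K$ be a non-Abhyankar valued function field of dimension $d$, and assume \eqref{bound}. Note that $d\ge2$, and hence $p^2>d!$.

\subsection{A degeneration}

\subsubsection{The center}
Let $X$ be a normal projective model of $K$ with a very ample divisor $H$, and let $n$ be large. View $V=H^0(X,nH)$ as a subspace of $K$, and choose a basis $s_1,\dots,s_N$ such that $|\sum c_is_i|=\max_{c_i\ne0}|s_i|$ for $c_i\in k$. We can assume that $s_1=1$. For the embedding $X\subset\bP^{N-1}$, Riemann--Roch and adjunction give
\begin{equation}\label{asymp}
\deg X=(d!+o(1))N,\qquad 2g=((d-1)\,d!+o(1))N\qquad(n\to\infty),
\end{equation}
where $g$ is the genus of a generic curve section.

Choose $y_1,\dots,y_\rho\in K$ whose values form a basis of the group generated by the $|s_i|$. Adjoin independent constants $w_1,\dots,w_\rho$ as in Lemma \ref{constlem}, and put $t_a=w_ay_a\in K(w)$. Thus $K(w)$ is the function field of $X$ over $k(t)$, and the valuation of $k(t)$ is monomial with residue field $k$. Let $\tau_i$ be the Laurent monomial in $t$ with $|\tau_i|=|s_i|$. From now on we use $s_i/\tau_i$ as homogeneous coordinates.

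Let $\xi_1$ be the point whose coordinates are the residues of the units $s_i/\tau_i\in K(w)$, and let $\Sigma\subset\bP^{N-1}_k$ be its Zariski closure. By the choice of the basis these residues are linearly independent over $k$, so {\em $\Sigma$ spans $\bP^{N-1}$}. For large $n$ the values of ratios of elements of $V$ span $|K^\times|\otimes\mathbb Q$, and the residues of such ratios include a transcendence basis of $\wt K$. Then the residue field $\wt K(w)$ of $K(w)$ is algebraic over $k(\xi_1)$. In particular, $\dim\Sigma=\rho+\trdeg_k\wt K\le d-1$.

\subsubsection{The special fiber}
Over the completed algebraic closure of $k(t)$, let $Y$ be the special fiber of the normalization of the formal closure of $X$ in $\bP^{N-1}$. It is a reduced $k$-scheme of pure dimension $d$ with a finite morphism $\psi\colon Y\to\bP^{N-1}_k$. The cycle $\psi_*[Y]$ has degree $\deg X$, and $\Sigma\subset\psi(Y)$.

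\begin{lem}\label{redlem}
Let $\Phi\supset k(t)$ be as in Section \ref{discsec}. Then the normalization of the formal closure of $X_\Phi$ in $\bP^{N-1}_{\Phi^\circ}$ has a geometrically reduced special fiber. Geometrically, this fiber is the base change of $Y$.
\end{lem}
\begin{proof}
Let $\Omega\supset\Phi$ be complete and algebraically closed. Fix a standard chart with coordinate ring $A=k[s_j/s_i]$, and restrict to $A$ the spectral seminorm of the corresponding $\Omega$-affinoid domain. For $L=\Phi$ or $\Omega$, the tensor seminorm on $A\otimes_kL$ has graded ring $\gr(A)\otimes_k\gr(L)$. This ring is reduced because $k$ is perfect, so the tensor seminorm is power-multiplicative. It is at most $1$ on the coordinates of the chart and dominates the spectral seminorm, so the two are equal. Since $|\Phi^\times|=|\Omega^\times|$, we have $\gr(\Omega)=\gr(\Phi)\otimes_{\wt\Phi}\wt\Omega$. Hence the reduction over $\Omega$ is the base change of the reduction over $\Phi$. It is also the base change of $Y$.
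\end{proof}

\subsection{Curves through many points}

\subsubsection{The special curve}
Put $N_2=\dim V^2$ and $r=N-\lceil\sqrt{2N_2}\,\rceil$. Since $N_2=O(N)$, the ratio $r/N$ tends to $1$. In the next lemma we work over a large algebraically closed extension of $k$.

\begin{lem}\label{bertinilem}
Let $n$ be large. Let $\xi_1,\dots,\xi_r$ be independent generic points of $\Sigma$, and let $h_1,\dots,h_{d-1}$ be generic linear forms vanishing at them. Then every irreducible component of $Y\cap\{h=0\}$ which meets some $\psi^{-1}(\xi_i)$ is a curve, at whose generic point $Y$ is smooth and the intersection is transversal. The number of these components is less than $p^2$.
\end{lem}
\begin{proof}
Let $\xi_0$ be one more independent generic point of $\Sigma$.

Step 1. {\it For $i\le r$ the projection from $\xi_1,\dots,\xi_i$ is quasi-finite on $\psi(Y)$ at $\xi_0$.} Let $\Sigma_i\subset Y_i\subset\bP^{N-1-i}$ be the closures of the images of $\Sigma$ and $\psi(Y)$. Suppose that the claim holds for some $i<r$ and fails for $i+1$. Then $Y_i$ contains the line through two independent generic points of $\Sigma_i$, and hence all secants of $\Sigma_i$. A quadratic form vanishing on all secants of a spanning set is zero. So $Y_i$ lies on no quadric, and the quadratic forms span a space of dimension at least $\binom{N-i+1}2>N_2$ on $\psi(Y)$. This is impossible, since the reductions of the quadrics through $X$ vanish on $\psi(Y)$.

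Step 2. {\it A bound on inseparability.} Let $g_1,\dots,g_d$ be generic linear forms vanishing at $\xi_0,\dots,\xi_r$. By Step 1 and symmetry, each $\xi_i$ is an isolated point of $\psi(Y)\cap\{g=0\}$, and the intersection multiplicity $e$ with $\psi_*[Y]$ is the same at all of them. The refined B\'ezout theorem \cite[\S12.3]{Ful} gives $(r+1)e\le\deg X$. So $e\le d!<p^2$ for large $n$, by \eqref{asymp}.

Let $Y_\alpha$ run over the components of $Y$ whose image contains $\Sigma$. These are exactly the components meeting any given $\psi^{-1}(\xi_i)$, and there are at most $e$ of them. Let $W$ be the space of linear forms vanishing at $\xi_1,\dots,\xi_r$, and let $g_0\in W$ be non-zero at $\xi_0$. The map $(g_i/g_0)\colon Y_\alpha\dashrightarrow\mathbf A^d$ is generically finite, and its inseparable degree is at most $e<p^2$. Therefore its differential has generic rank at least $d-1$. A fortiori, the map defined by $W$ is generically finite on $Y_\alpha$ and has rank at least $d-1$.

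Step 3. {\it End of proof.} By Step 1 and symmetry, the points of $\psi^{-1}(\xi_i)$ are isolated in the base locus of $W$. So the components in question are not contained in the base locus. Away from it, $Y_\alpha\cap\{h=0\}$ is an irreducible curve by Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jou}. The pairs $(y,h)$ with $h(y)=0$ form a vector bundle over the complement of the base locus in $Y_\alpha$. Hence the generic point of the curve is generic in $Y_\alpha$, and the $h_i$ are generic among the members of $W$ vanishing there. Their differentials are independent by Step 2.
\end{proof}

\subsubsection{The $\delta$-invariant}
Let $\Omega\supset k(t)$ be complete and algebraically closed. Let $H_1,\dots,H_{d-1}$ be linear forms over $\Omega^\circ$ whose reductions $h_i$ are as in Lemma \ref{bertinilem}. Assume that they meet $X_\Omega$ transversally in a connected curve $C$ inside its smooth locus. Let $\gC\to\gY$ be the finite morphism between the normalized closures of $C$ and $X_\Omega$. Let $\delta_i$ be the sum of the $\delta$-invariants of $\gC_s$ at the points over $\xi_i$.

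\begin{lem}\label{deltalem}
If $n$ is large, then $2\delta_1<(p-1)(p-2)$.
\end{lem}
\begin{proof}
We first show that $\delta_i$ depends only on $Y$, $h$ and $\xi_i$. This needs an argument because $Y$ may fail to be Cohen--Macaulay. Let $\Spf R\subset\gY$ be an affine neighborhood of $\psi^{-1}(\xi_i)$, so small that $Y\cap\{h=0\}$ is a smooth transversal intersection at all its other points. Let $\Spf R'$ be its preimage in $\gC$. The Koszul complex ${\rm Kos}(H;R)$ maps to $R'$. This map is a quasi-isomorphism on the generic fiber and away from $\psi^{-1}(\xi_i)$, where the linear section is smooth over $\Omega^\circ$.

Since $R$ is coherent, the cohomology modules of the cone are finitely presented over $R$. They are killed by a non-zero constant and have finite support, so they are finitely presented torsion $\Omega^\circ$-modules. Such a module is a sum of modules $\Omega^\circ/\varpi$, so its derived reduction to $\wt\Omega$ has Euler characteristic zero. Therefore $\delta_i$ is the Euler characteristic of the cone of the map from ${\rm Kos}(h;R\otimes\wt\Omega)$ to the normalization of $R'\otimes\wt\Omega$. The latter is the normalization of the reduced curve $\{h=0\}$. This proves the claim.

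Any permutation of $\xi_1,\dots,\xi_r$ is induced by a $k$-automorphism of $\wt\Omega$ which fixes the $h_i$. Hence $\delta_1=\dots=\delta_r$. Let $C_0$ be the union of the components of $\gC_s$ which pass through a point over some $\xi_i$. It has fewer than $p^2$ components, and $\gC_s$ is reduced and connected. Therefore
$$r\delta_1-p^2\le-\chi(\cO_{C_0})\le h^1(\cO_{C_0})\le h^1(\cO_{\gC_s})=g.$$
By \eqref{asymp}, $2\delta_1\le(d-1)\,d!+o(1)$, and we conclude by \eqref{bound}.
\end{proof}

\subsection{The main theorem}

\begin{theor}\label{cutth}
If \eqref{bound} holds, then every non-Abhyankar valued function field $K$ of dimension $d$ is cuttable.
\end{theor}
\begin{proof}
Keep the above notation and fix a large $n$. Let $k'/k$ be generated by the coordinates of the following data: independent generic points $\xi_2,\dots,\xi_r$ of $\Sigma$; generic linear forms $\lambda_0,\dots,\lambda_{d-1}$ vanishing at these points; and further linear forms $\lambda'_0,\dots,\lambda'_{d-1}$ with independent indeterminate coefficients. Put $K'=\Frac(K\otimes_kk'(w))$ and $E=k'(t)\subset K'$. By Lemma \ref{constlem} it suffices to prove that $K'$ is cuttable.

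Choose a Laurent monomial $\varpi$ in $t$ with $|\varpi|<1$, and put $\ell_i=\lambda_i+\varpi\lambda'_i$. Let $f_i\in K'$ be the rational function $\ell_i/\ell_0$ on $X_E$, and let $F=E(f_1,\dots,f_{d-1})$. The forms $\ell_i$ are generic over $k$. So the forms $H_i=\ell_i-f_i\ell_0$ cut out a generic curve section $C\subset X_F$. It is smooth and geometrically connected, it avoids the singular locus of $X$, and its function field is $K'$.

The point $\xi_1$ is generic in $\Sigma$ over $k'$. Hence $\lambda_0(\xi_1)\neq0$ and $\wt f_i=(\lambda_i/\lambda_0)(\xi_1)$. The projection from $\xi_2,\dots,\xi_r$ is generically finite on $\Sigma$ by Step 1 of Lemma \ref{bertinilem}. Since $\dim\Sigma\le d-1$, so is its generic further projection $(\lambda_0:\dots:\lambda_{d-1})$. Thus $\wt{K'}$ is algebraic over $\wt F$. Also, $|K'^\times|/|E^\times|$ is torsion. So $K'/F$ is valuation-algebraic. If $|F^\times|$ is discrete, we are done by Theorem \ref{curveth}.

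Otherwise let $\Phi=F^\natural$, and let $\Omega\supset K'^\natural$ be complete and algebraically closed. The point $x^\natural$ specializes to $\xi_1$. The reductions $h_i=\lambda_i-\wt f_i\lambda_0$ of the $H_i$ are generic among the forms vanishing at $\xi_1,\dots,\xi_r$. By Lemmas \ref{redlem} and \ref{bertinilem}, the normal model of $C_\Phi$ is smooth at the generic points of the components through the specialization $\zeta$ of $x^\natural$. Its special fiber is reduced, so it is geometrically reduced at $\zeta$. Consequently, near $\zeta$ this model stays normal over $\Omega$, and its geometric $\delta$-invariant at $\zeta$ is at most $\delta_1$. By Lemma \ref{deltalem}, Theorem \ref{curveth} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainth}]
The inequality \eqref{bound} persists when $d$ decreases. By induction on dimension, all valued function fields of dimension at most $d$ satisfy (U). Indeed, for Abhyankar fields this is Lemma \ref{abhlem}, and for the others it follows from Theorem \ref{cutth} and Lemma \ref{cutlem}.

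Consider a valuation of height one on an integral variety $X$ of dimension at most $d$, and a closed subset $D\subsetneq X$. Let $\Spec A$ be an affine neighborhood of the center, and let $0\ne b\in A$ vanish on $D$. Take $a_0,\dots,a_r$ as in (U), and let $V$ be the schematic closure of $V(a_0,\dots,a_r)$ in $X$. Then ${\rm Bl}_V(X)$ is regular at the center, and the preimage of $D\cup V$ is the snc divisor $\{a_0=0\}$ there. This applies to all blowings up of $X$ as well, so the valuation is log uniformizable.

Finally, the main theorem of \cite[\S2.3]{Tem23} states that, in a class of quasi-excellent schemes closed under modifications and closed immersions, log uniformizability of all valuations of height one implies that of all valuations. We apply it to the $k$-varieties of dimension at most $d$.
\end{proof}

\end{document}
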